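\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\KR}{\mathsf{KR}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ltest}{\ell_{\rm test}}
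\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\modelbox}[2]{\begin{center}\fbox{\parbox{0.93\textwidth}{\textbf{#1}\par #2}}\end{center}}

\title{When is kernel renormalization exact, and what replaces it?\\
Deep Bayesian networks with proportional scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Kernel renormalization} is a widely used description of Bayesian neural networks whose widths are proportional to the sample size. It predicts that the network behaves as a Gaussian process whose kernel is adjusted by a few scalar order parameters. The prediction is exact for linear networks. For nonlinear networks it rests on a Gaussian equivalence hypothesis, and its validity has been an open question.

We answer this question for fully connected networks of any fixed depth with a smooth odd activation, Gaussian inputs and arbitrary labels. To leading order, the log-evidence equals that of a \emph{conditionally Gaussian} network, in which boundedly many neurons per layer keep their nonlinearity and all other neurons are linear and noisy. With $n$ samples, input dimension $d$ and width $k$, kernel renormalization is exact when $n\le c\min(k,\sqrt{kd})$. It is false when $n\ge C\sqrt{kd}$ and the labels have a nonlinear single-index component. For one hidden layer and $n\ll d$, we give an explicit variational formula that holds in both phases.

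The proof adapts the conditional Gaussian equivalence method of Wen, Hu, Lu, Fan and Misiakiewicz. Its main new ingredient is a partial central limit theorem that holds with a large enough exponential probability to survive conditioning on the data.
\end{abstract}

\tableofcontents

\section{Introduction}

Bayesian neural networks let us study the effect of width, depth and sample size without reference to a training algorithm. If the widths tend to infinity at fixed sample size, the prior becomes a Gaussian process and inference reduces to kernel regression \cite{Neal,Lee,Matthews}. Much recent work concerns the \emph{proportional regime}, in which the widths grow at the same rate as the sample size and this reduction breaks down \cite{LS,Pacelli,Baglioni,HZ,CKZ}.

Consider a network with $L$ hidden layers of widths $k_1,\dots,k_L$, and set $k_0=d$, $k_{L+1}=1$:
\begin{equation}\label{eq:net}
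h^0=x,\qquad g^\ell=W_\ell h^{\ell-1},\qquad h^\ell=\sigma(g^\ell),\qquad f_\theta(x)=W_{L+1}h^L .
\end{equation}
Under the prior, the matrices $W_\ell\in\R^{k_\ell\times k_{\ell-1}}$ have independent $N(0,1/k_{\ell-1})$ entries, and $\theta=(W_1,\dots,W_{L+1})$. Let $\varphi_\Delta$ be the $N(0,\Delta)$ density. Given samples $(x_i,y_i)_{i\le n}$, the central object is the \emph{evidence}, or partition function,
\begin{equation}\label{eq:Z}
Z=\E_\theta\prod_{i=1}^n\varphi_\Delta\big(y_i-f_\theta(x_i)\big).
\end{equation}
It drives Bayesian model selection, and $-\log Z$ is the cumulative log-loss of the posterior predictive distribution when the samples are revealed one at a time.

Li and Sompolinsky \cite{LS} computed \eqref{eq:Z} for linear networks and proposed that their answer extends to nonlinear ones. Pacelli et al.\ \cite{Pacelli} derived such an extension by assuming that certain sums of hidden features are Gaussian. Write $\cN(\by;\Gamma)$ for the density of $N(0,\Gamma)$ at $\by=(y_i)_{i\le n}$. For one hidden layer of width $k$, the prediction is
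\begin{equation}\label{eq:KR1}
\log Z=\log\E_Q\,\cN(\by;\,QK+\Delta I)+o(n),\qquad Q\sim\chi^2_k/k,
\end{equation}
where $K_{ij}=\E_w[\sigma(\langle w,x_i\rangle)\sigma(\langle w,x_j\rangle)]$ is the infinite-width kernel. This is \emph{kernel renormalization} (KR). It agrees well with simulations \cite{Pacelli,Baglioni}, and it underlies the common view that networks in the proportional regime are equivalent to kernel methods. To our knowledge it has been justified for nonlinear networks only when the labels are drawn from the prior itself \cite{CTB,CTBB}, in which case no renormalization takes place. This leaves the question: \emph{for which data is kernel renormalization exact, and what is the answer when it is not?}

Our starting point is the work of Wen, Hu, Lu, Fan and Misiakiewicz \cite{Wen} on convex risk minimization with random features. They showed that when Gaussian equivalence fails in their model, the failure is confined to a component of bounded dimension. Keeping that component and Gaussianizing the rest restores the correct asymptotics. We show that the same principle governs \eqref{eq:Z}. Here the non-Gaussian component consists of finitely many neurons, which the posterior selects for itself.

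\subsection{An example: orthogonal inputs}

Take one hidden layer with readout $a=W_2^\sT\in\R^k$, and suppose the inputs are orthogonal with norm $\sqrt d$. All preactivations are then independent standard Gaussians, so
\[
Z=\E_a\prod_{i=1}^n p_a(y_i),\qquad p_a=\text{density of }\sum_{j=1}^k a_j\sigma(G_j)+\sqrt\Delta\,G_0 .
\]
Assume $\E\sigma(G)=0$ and $\E\sigma(G)^2=1$. If every $a_j$ is small, $p_a$ is close to a Gaussian density of variance $|a|^2+\Delta$. This gives \eqref{eq:KR1} with $Q=|a|^2$.

Moving $Q$ away from $1$ has prior probability about $e^{-k(Q-1-\log Q)/2}$. But giving a single neuron a readout $b$ of order one has probability about $e^{-kb^2/2}$, which is on the same exponential scale. That neuron adds the non-Gaussian variable $b\sigma(G)$ to every output, and so changes the log-likelihood by order $n$. A central limit theorem for typical weights cannot detect this effect. Theorem~\ref{thm:explicit} makes this informal calculation rigorous.

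\subsection{Summary of main results}

Let $Z_{\bfm}$ be the evidence of the network in which the first $m_\ell$ neurons of layer $\ell$ use $\sigma$, and the others use a linear activation with added Gaussian noise. The case $\bfm=\mathbf 0$ is kernel renormalization.
\begin{enumerate}
\item[(1)] \emph{Conditional Gaussian universality.} At every depth and every proportional scaling, $n^{-1}\log Z$ is approximated to any accuracy by $n^{-1}\log Z_{\bfm}$ with $\bfm$ bounded (Theorem~\ref{thm:main}). The result extends to the test risk of a posterior sample.
\item[(2)] \emph{Exactness of KR.} If $n$ is a small multiple of $\min(k,\sqrt{kd})$, one can take $\bfm=\mathbf 0$ (Theorem~\ref{thm:exact}). This proves \eqref{eq:KR1} in that range and identifies its correct form for deep networks.
\item[(3)] \emph{Failure of KR.} If $n$ is a large multiple of $\sqrt{kd}$ and the labels correlate with the nonlinear part of a single neuron, KR underestimates $Z$ by a factor $e^{cn}$ (Theorem~\ref{thm:fail}).
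\item[(4)] \emph{An explicit formula.} For $L=1$ and $n/d\to0$, we compute the limit of $n^{-1}\log Z$ in both phases (Theorem~\ref{thm:explicit}).
\end{enumerate}
Section~\ref{sec:model} defines the equivalent networks, Section~\ref{sec:results} states the results, and Section~\ref{sec:outline} outlines the proof. Complete proofs are in the appendices.

\subsection{Additional related work}

Exact results for linear Bayesian networks appear in \cite{HZ,Bassetti}, and a perturbative expansion for weakly nonlinear ones in \cite{HZ2}. Cui, Krzakala and Zdeborov\'a \cite{CKZ} conjectured that a deep network is equivalent to a noisy linear model when teacher and student share the same prior. Camilli et al.\ \cite{CTB,CTBB} proved this by linearizing one layer at a time. Theirs are the closest rigorous results, and we also proceed layer by layer. Their analysis uses the fact that a posterior sample is then distributed according to the prior. For general labels this fails, and Theorem~\ref{thm:fail} shows that complete linearization fails with it. The matched problem with quadratically many samples is studied in \cite{Maillard,Barbier}.

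Non-rigorous theories in other scalings predict that some neurons become non-Gaussian or acquire large readouts \cite{RSR,vMS}. The splitting of a weighted sum into a few large terms and a Gaussian remainder also appears in the large deviations of random projections \cite{JKP}.

From \cite{Wen} we take the conditional equivalent model and the plan of the proof: a partial central limit theorem, localization, and swapping of samples, with a perturbation to reach the test risk. This plan builds on \cite{KM,HL,MS}. The localization in \cite{Wen} relies on convexity, and its central limit theorem on Wiener chaos estimates. Our posterior is not log-concave, and our hidden layers have non-Gaussian inputs, so we use symmetry and Gaussian isoperimetry instead. The rigidity estimate in Appendix~\ref{app:clt} is related to lazy training \cite{COB}.

\section{The Conditional Gaussian Equivalent network}\label{sec:model}

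\subsection{Splitting the activation}

Let $G\sim N(0,1)$. For an odd activation with $\E\sigma(G)^2=1$, set
\[
\mu=\E\sigma'(G),\qquad \nu=\sqrt{1-\mu^2},\qquad \sigma_\perp(t)=\sigma(t)-\mu t,\qquad \kappa=\|\sigma'\|_\infty .
\]
Then $\sigma_\perp$ is odd, $\E\sigma_\perp'(G)=\E[G\sigma_\perp(G)]=0$, and $\E\sigma_\perp(G)^2=\nu^2$. We write $X\in\R^{n\times d}$ for the input matrix, $z=(x,y)$ for a generic sample, $|\cdot|$ for the Euclidean norm, and $k_{\min}=\min_{1\le \ell\le L}k_\ell$.

\subsection{The Gaussian Equivalent network and kernel renormalization}

The Gaussian Equivalent network replaces $\sigma_\perp(g^\ell)$ by $\nu\xi^\ell$, where the $\xi^\ell$ are standard Gaussian vectors drawn afresh for each sample. Integrating out the weights from the top layer down, as in \cite{LS}, gives its evidence exactly (Lemma~\ref{lem:collapse}).

\modelbox{Kernel renormalization}{
\begin{equation}\label{eq:KR}
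\begin{gathered}
Z_\KR=\E_{Q}\,\cN\big(\by;\,K^{(L)}+\Delta I\big),\qquad Q_\ell\sim\chi^2_{k_\ell}/k_\ell\ \text{ independently},\\
K^{(0)}=XX^\sT/d,\qquad K^{(\ell)}=Q_\ell\big(\mu^2K^{(\ell-1)}+\nu^2I\big).
\end{gathered}
\end{equation}}

Laplace's method turns \eqref{eq:KR} into the minimization over $Q$ of the effective action
\[
\sum_{\ell=1}^L\frac{k_\ell}{2}(Q_\ell-1-\log Q_\ell)-\log\cN\big(\by;K^{(L)}+\Delta I\big).
\]

\begin{remark}[Relation with earlier formulas]
For $L=1$, formulas \eqref{eq:KR1} and \eqref{eq:KR} agree up to $o_\P(n)$ under the assumptions below. To see this, expand $K$ in Hermite polynomials. The norms $|x_i|/\sqrt d$ tend to $1$ uniformly, and the off-diagonal terms of degree at least three have squared Frobenius norm $O_\P(n^2d^{-3}\log^3n)$. Hence $\|K-\mu^2XX^\sT/d-\nu^2I\|_\op\to0$, which suffices because $\nu>0$.

For $L\ge2$, it was proposed to multiply the infinite-width kernel by a scalar \cite{LS}, or to pass the renormalized kernel through the nonlinear kernel map \cite{Pacelli}. The recursion \eqref{eq:KR} does neither. In it, $Q_{\ell-1}$ affects only the part of the kernel that layer $\ell$ transmits linearly.
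\end{remark}

\subsection{The Conditional Gaussian Equivalent network}

Let $\bfm=(m_1,\dots,m_L)$ with $0\le m_\ell\le k_\ell$.

\modelbox{Conditional Gaussian Equivalent (CGE) network of type $\bfm$}{
\[
h^0=x,\quad g^\ell=W_\ell h^{\ell-1},\quad
h^\ell_j=\begin{cases}\sigma(g^\ell_j),&j\le m_\ell,\\ \mu g^\ell_j+\nu\xi^\ell_j,&j>m_\ell,\end{cases}
\quad f^{\bfm}_\theta(x,\xi)=W_{L+1}h^L .
\]}

The prior on $\theta$ is unchanged. Given a test loss $\ltest$, define the likelihood of one sample and the test risk by
\[
p^{\bfm}_\theta(z)=\E_\xi\,\varphi_\Delta\big(y-f^{\bfm}_\theta(x,\xi)\big),\qquad
\cR^{\bfm}(\theta)=\E_{z,\xi}\,\ltest\big(y,f_\theta^{\bfm}(x,\xi)\big).
\]
The \emph{perturbed evidence} is
\[
Z_{\bfm}(\tau)=\E_\theta\Big[e^{n\tau\cR^{\bfm}(\theta)}\prod_{i=1}^np^{\bfm}_\theta(z_i)\Big],\qquad \tau\in[-1,1].
\]
Type $(k_1,\dots,k_L)$ is the original network, for which we write $Z(\tau)$ and $\cR$. Type $\mathbf 0$ gives $Z_\KR(\tau)$. We omit the argument when $\tau=0$.

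For $L=1$, the CGE network is
\[
\sum_{j\le m}b_j\sigma(\langle w_j,x\rangle)+\langle v,x\rangle+\nu\sqrt Q\,G .
\]
This is a network of bounded width with a skip connection and a learned noise level.

\section{Main results}\label{sec:results}

\subsection{Assumptions}

The following assumptions hold throughout.

\begin{assumption}[Proportional scaling]
The depth $L$ and the variance $\Delta>0$ are fixed, and $n\to\infty$. For a constant $C_0$, we have $C_0^{-1}\le k_\ell/n\le C_0$ for $1\le\ell\le L$, and $d\ge n/C_0$.
\end{assumption}

\begin{assumption}[Activation]
The function $\sigma$ is odd and $C^2$, with $\sigma'$ and $\sigma''$ bounded. Moreover $\E\sigma(G)^2=1$ and $0<|\mu|<1$.
\end{assumption}

\begin{assumption}[Data and test loss]
The samples $z_i=(x_i,y_i)$ are i.i.d., with $x\sim N(0,I_d)$ and $\E y^4\le C_y$ for a constant $C_y\geq1$. The test loss takes values in $[0,1]$ and is $1$-Lipschitz in its second argument.
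\end{assumption}

Suitable multiples of $\tanh$ and $\mathrm{erf}$ are admissible. The conditional law of $y$ given $x$ is arbitrary and may depend on $n$, and $d$ may be much larger than $n$.

\subsection{Universality under the Conditional Gaussian network}

\begin{theorem}[Universality of the evidence]\label{thm:main}
Fix $\tau\in[-1,1]$.
\begin{enumerate}
\item[(a)] For every fixed $\bfm$, we have $\log Z(\tau)\ge\log Z_{\bfm}(\tau)-o_\P(n)$.
\item[(b)] For every $\eps>0$ there is $\bfm$, depending only on $\eps$ and the constants in the assumptions, such that for all large $n$,
\[
\P\big(\log Z(\tau)\le\log Z_{\bfm}(\tau)+\eps n\big)\ge1-\eps .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Universality of the test risk]\label{cor:risk}
Suppose that $n^{-1}\log Z_{\bfm}(\tau)\to F_{\bfm}(\tau)$ in probability for all fixed $\bfm$ and $\tau$, and let $F=\sup_{\bfm}F_{\bfm}$. Then $n^{-1}\log Z(\tau)\to F(\tau)$ in probability. If $F$ is differentiable at $0$, the risk $\cR(\theta)$ of a posterior sample converges in probability to $F'(0)$.
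\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main}. For $\tau>0$, the posterior probability that $\cR\ge F'(0)+\eps$ is at most $e^{-n\tau(F'(0)+\eps)}Z(\tau)/Z$. This tends to zero if $\tau$ is small enough. The lower tail is handled with $\tau<0$.
\end{proof}

\subsection{The range of validity of kernel renormalization}

\begin{theorem}[Kernel renormalization is exact at low load]\label{thm:exact}
There is $c_0>0$, depending only on $\sigma,L,\Delta,C_y$, with the following property. Suppose that either
\begin{enumerate}
\item[(i)] $n(n+d)\le c_0\,d\,k_{\min}$, or
\item[(ii)] $L=1$ and $\limsup\ \kappa^2\,\E[y^2]\,(n/k_1)\,(1+\sqrt{n/d})^2<\Delta^2$.
\end{enumerate}
Then there is a constant $C$ such that for every $\tau\in[-1,1]$,
\[
-o_\P(n)\le\log Z(\tau)-\log Z_\KR(\tau)\le C\tau^2n+o_\P(n).
\]
In particular, $\log Z=\log Z_\KR+o_\P(n)$.
\end{theorem}

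The error is quadratic in $\tau$, so the proof of Corollary~\ref{cor:risk} applies. If $n^{-1}\log Z_\KR(\tau)$ has a limit that is differentiable at $0$, the test risk of a posterior sample converges to the value predicted by KR.

\begin{theorem}[Kernel renormalization fails at high load]\label{thm:fail}
Fix $a_0,\varrho>0$. Suppose that $k_{\min}\ge a_0n$, and that for each $n$ there is a unit vector $u$ with
\[
\big|\E[y\,\sigma_\perp(\langle u,x\rangle)]\big|\ge\varrho .
\]
There are $c_1,c>0$, depending only on $\sigma,L,\Delta,C_y,a_0,\varrho$, such that if $k_1d\le c_1n^2$, then with probability tending to one,
\[
\log Z\ge\log Z_\KR+cn .
\]
\end{theorem}

For example, the labels $y=\sigma(\langle u,x\rangle)+\text{noise}$ satisfy the hypothesis with $\varrho=\nu^2$. For equal widths $k\ge n/(c_0/2)$, the two theorems therefore place the breakdown of KR at $n\asymp\sqrt{kd}$, up to constant factors.

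\begin{theorem}[Explicit formula for high-dimensional inputs]\label{thm:explicit}
Let $L=1$, $n/k_1\to\alpha$ and $n/d\to0$, and let the law $\pi$ of $y$ be fixed. For $b\in\R^m$, let $p_{Q,b}$ be the density of $\sum_{j\le m}b_j\sigma(G_j)+\sqrt{Q+\Delta}\,G_0$, with independent standard Gaussians $G_j$. Then, in probability,
\begin{equation}\label{eq:explicit}
\frac1n\log Z\longrightarrow\sup_{m\ge0}\ \sup_{Q>0,\ b\in\R^m}\left\{\int\log p_{Q,b}\,d\pi-\frac{Q-1-\log Q+|b|^2}{2\alpha}\right\}.
\end{equation}
The limit of $n^{-1}\log Z_\KR$ is the same supremum restricted to $b=0$.
\end{theorem}

\subsection{Discussion}

\paragraph{Two mechanisms of failure.}
In Theorem~\ref{thm:fail}, about $M=\sqrt{k/d}$ neurons align with $u$. Their incoming weights cost order $Md$ and their readouts cost order $k/M$, while the likelihood gains order $n$.

Formula \eqref{eq:explicit} shows a second mechanism, which needs no alignment. Let $\sigma$ be bounded and let $\pi$ be the law of $\sigma(G_1)+\sqrt\Delta G_0$. With $b=1$ and $Q\to0$, the integral in \eqref{eq:explicit} approaches minus the differential entropy of $\pi$. Since $\pi$ is not Gaussian, this exceeds the supremum of the integral over $b=0$. Hence KR fails for all large $\alpha$, even though $n\ll d$.

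\paragraph{What is not covered.}
When $n\asymp d$ and KR fails, Theorem~\ref{thm:main} reduces the problem to a network with boundedly many nonlinear neurons, but we do not evaluate the evidence of that network in closed form. Our statements on the test risk concern a posterior sample, and not the posterior mean. We also do not treat activations that are not odd, such as ReLU.

\section{Proof outline for Theorem~\ref{thm:main}}\label{sec:outline}

We convert the layers one at a time, from the top down. Each conversion has three steps.
\begin{description}
\item[Step 1.] (\emph{Partial central limit theorem.}) Neurons with small outgoing weights act as a linear map plus independent noise, outside a set of prior probability $e^{-\Lambda n}$. The rate $\Lambda$ can be made arbitrarily large.
\item[Step 2.] (\emph{Localization.}) By symmetry, we may assume that only the first $m$ neurons have large outgoing weights.
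\item[Step 3.] (\emph{Lindeberg swapping.}) Every intermediate posterior has density $e^{O(n)}$ with respect to the prior. So Step 1 remains valid under it, and we can exchange the likelihoods of the samples one by one.
\end{description}

\subsection{A partial central limit theorem}

\begin{definition}
A map $h:\R^d\to\R^{k'}$ is \emph{$(R,\eta)$-regular} if it is odd, $R$-Lipschitz, and satisfies $\big|\E|h(x)|^2/k'-1\big|\le\eta$.
\end{definition}

\begin{theorem}[Replacing neurons with small outgoing weights]\label{thm:clt}
Fix an integer $r$ and $R,\Lambda,\eps>0$. There are $\delta,\eta>0$ such that the following holds for all large $n$, all $k\le C_0n$ and all $k'\ge n/C_0$. Suppose that
\begin{itemize}
\item $h:\R^d\to\R^{k'}$ is $(R,\eta)$-regular;
\item $A\in\R^{k\times r}$ has $\|A\|_F\le R$, and its rows satisfy $|a_j|\le\delta$;
\item $F(z,u)$ satisfies $|F|\le R$ and is $R$-Lipschitz in $u\in\R^r$.
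\end{itemize}
If $W\in\R^{k\times k'}$ has independent $N(0,1/k')$ entries and $\xi\sim N(0,I_k)$, then
\[
\P_W\Big(\Big|\E_zF\big(z,A^\sT\sigma(Wh(x))\big)-\E_{z,\xi}F\big(z,A^\sT(\mu Wh(x)+\nu\xi)\big)\Big|>\eps\Big)\le e^{-\Lambda n}.
\]
\end{theorem}

The linear term $\mu A^\sT Wh$ must be kept, because an event of probability $e^{-O(n)}$ can change it by order one. The proof, in Appendix~\ref{app:clt}, shows that no such event can move the nonlinear term.

\subsection{Lindeberg swapping for one layer}

\begin{proposition}\label{prop:layer}
Fix $\tau$, a layer $\ell$, and integers $m_{\ell+1},\dots,m_L$. Consider the types
\[
\mathsf A=(k_1,\dots,k_\ell,m_{\ell+1},\dots,m_L),\qquad
\mathsf B=(k_1,\dots,k_{\ell-1},m,m_{\ell+1},\dots,m_L).
\]
\begin{enumerate}
\item[(a)] For every fixed $m$, we have $\log Z_{\mathsf A}(\tau)\ge\log Z_{\mathsf B}(\tau)-o_\P(n)$.
\item[(b)] For every $\eps>0$ there is $m$, depending only on $\eps$, on $m_{\ell+1},\dots,m_L$ and on the constants in the assumptions, such that for large $n$ we have $\log Z_{\mathsf A}(\tau)\le\log Z_{\mathsf B}(\tau)+\eps n$ with probability at least $1-\eps$.
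\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:swap}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), apply Proposition~\ref{prop:layer}(a) with $\ell=L,L-1,\dots,1$. For (b), choose $m_L,m_{L-1},\dots,m_1$ in this order, using Proposition~\ref{prop:layer}(b) with $\eps/L$.
\end{proof}

\appendix

\section{Preliminaries}

\subsection{Standard Gaussian estimates}

We use the following facts \cite{Ledoux,Vershynin}. Let $g$ be a standard Gaussian vector.
\begin{enumerate}
\item[(G1)] The Poincar\'e inequality states that $\Var\phi(g)\le\E|\nabla\phi(g)|^2$. If $\phi$ is $B$-Lipschitz, then $\E e^{\phi(g)-\E\phi(g)}\le e^{B^2/2}$.
\item[(G2)] If $\P(g\in\cA)\ge1/2$, then $\P(\mathrm{dist}(g,\cA)>t)\le e^{-t^2/2}$.
\item[(G3)] For $p\ge q$, the singular values of a $p\times q$ standard Gaussian matrix lie within $\sqrt q+t$ of $\sqrt p$, with probability at least $1-2e^{-t^2/2}$.
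\item[(G4)] The variable $\chi^2_{k-m}/k$, with $m$ fixed, satisfies a large deviation principle with speed $k$ and rate $(Q-1-\log Q)/2$. On a compact subset of $(0,\infty)$, its density is within constant factors of the density of $\chi_k^2/k$.
\end{enumerate}

Let $h$ be $(R,\eta)$-regular and let $x,x'$ be independent inputs. Oddness and (G1) give
\begin{equation}\label{eq:reg}
\E h(x)=0,\quad\Cov(h(x))\preceq R^2I,\quad\Var|h(x)|\le R^2,\quad\E\langle h(x),h(x')\rangle^2\le R^4k'.
\end{equation}
Hence the Gram matrix of $h(x)/\sqrt{k'}$ and $h(x')/\sqrt{k'}$ tends to $I_2$ in probability as $\eta\to0$ and $k'\to\infty$, uniformly in $h$.

\subsection{Basic bounds for the evidence and the hidden layers}

\begin{lemma}\label{lem:apriori}
There is $\Lambda_0\ge1$, depending only on $\sigma,L,\Delta,C_y$, with the following property. Let $S\subset[n]$ and suppose that
\begin{equation}\label{eq:data}
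\sum_{i\in S}\big(y_i^2+|x_i|^2/d\big)\le(C_y+2)n .
\end{equation}
Then for all types $\bfm(i)$, every set $\cG$ of prior probability at least $1/4$, and every weight $\omega(\theta)\in[e^{-n},e^n]$,
\[
\E_\theta\Big[\omega\,\one_{\cG}\prod_{i\in S}p_\theta^{\bfm(i)}(z_i)\Big]\ge e^{-\Lambda_0n},
\qquad e^n\|\varphi_\Delta\|_\infty^{|S|}\le e^{\Lambda_0n}.
\]
\end{lemma}

\begin{proof}
Since $|\sigma(t)|\le\kappa|t|$, induction on the layers gives $\E_{\theta,\xi}f_\theta^{\bfm}(x,\xi)^2\le C(1+|x|^2/d)$, uniformly in $\bfm$. Conditioning on $\cG$ multiplies this bound by at most $4$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\log p_\theta^{\bfm}(z)\ge-\tfrac12\log(2\pi\Delta)-\big(y^2+\E_\xi f_\theta^{\bfm}(x,\xi)^2\big)/\Delta .
\end{equation}
Apply Jensen's inequality once more, under the prior conditioned on $\cG$.
\end{proof}

By Chebyshev's inequality, \eqref{eq:data} holds with probability $1-o(1)$. Call an event for the weights and the noise \emph{negligible} if its probability is $O(e^{-3\Lambda_0n})$. Under \eqref{eq:data}, a negligible event contributes a fraction $O(e^{-\Lambda_0n})$ to each of the integrals in Lemma~\ref{lem:apriori}.

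\begin{lemma}\label{lem:regular}
There are $R_0,R$ such that for every fixed $\eta>0$, outside a negligible event, all $\|W_\ell\|_\op\le R_0$ and the maps $h^0,\dots,h^{L-1}$ of the original network are $(R,\eta)$-regular.
\end{lemma}

\begin{proof}
The operator norm bounds follow from (G3), and they give the Lipschitz bounds. Oddness is clear. For the norms we use induction, starting from $\E|x|^2=d$.

Condition on an $(R,\eta')$-regular $h=h^{\ell-1}$ and set $S(W)=(\E_x|\sigma(Wh)|^2/k_\ell)^{1/2}$. By \eqref{eq:reg}, $S$ is $\kappa R/\sqrt{k_\ell}$-Lipschitz in Frobenius norm. So by (G1), it deviates from its mean by more than $t$ with probability at most $2e^{-ct^2n^2}$. Also $\E_WS^2=\E\sigma(G|h|/\sqrt{k_{\ell-1}})^2$, which tends to $1$ as $\eta'\to0$ and $n\to\infty$ by \eqref{eq:reg}. Choose $\eta'$ small in terms of $\eta$.
\end{proof}

\subsection{Integrating out the linear layers}

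\begin{lemma}\label{lem:collapse}
Let $\bfm=(m_1,\dots,m_{\ell-1},m,0,\dots,0)$. Write $h=h^{\ell-1}(x,\xi)$, and let $H$ be the matrix with rows $h^{\ell-1}(x_i,\xi_i)$, where the $\xi_i$ are independent. Take independent variables $Q_\ell\sim\chi^2_{k_\ell-m}/k_\ell$ and $Q_j\sim\chi^2_{k_j}/k_j$ for $j>\ell$. Set $P_j=Q_j\cdots Q_L$, $P_{L+1}=1$, and
\[
\lambda'=\mu^{2(L-\ell)}P_{\ell+1},\qquad\lambda=\mu^2Q_\ell\lambda',\qquad s=\Delta+\nu^2\sum_{j=\ell}^L\mu^{2(L-j)}P_j .
\]
Given $Q$, draw independently of each other and of the lower layers
\[
b\sim N(0,\lambda'I_m/k_\ell),\qquad v\sim N(0,\lambda I/k_{\ell-1}),\qquad w_1,\dots,w_m\sim N(0,I/k_{\ell-1}),
\]
and put $U=\sum_{j\le m}b_j\sigma(Hw_j)$. Then
\begin{equation}\label{eq:collapse}
Z_{\bfm}(\tau)=\E\big[e^{n\tau\cR(b,w,v)}\,\cN(\by-U-Hv;\,sI)\big],
\end{equation}
where $\cR(b,w,v)$ is the test risk of the predictor $\sum_jb_j\sigma(\langle w_j,h\rangle)+\langle v,h\rangle+\sqrt{s-\Delta}\,G$. In particular,
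\begin{equation}\label{eq:collapse0}
Z_{\bfm}=\E\,\cN(\by-U;\Gamma),\qquad\Gamma=\lambda HH^\sT/k_{\ell-1}+sI .
\end{equation}
\end{lemma}

\begin{proof}
Set $v_L=W_{L+1}^\sT$ and $v_{j-1}=W_j^\sT v_j$ for $j>\ell$. Then
\[
f_\theta^{\bfm}=\mu^{L-\ell}\langle v_\ell,h^\ell\rangle+\nu\sum_{j>\ell}\mu^{L-j}\langle v_j,\xi^j\rangle .
\]
Given $v_j$, the vector $v_{j-1}$ is $N(0,|v_j|^2I/k_{j-1})$. Hence $|v_j|^2=P_j$ for $j>\ell$, with the stated law.

The first $m$ coordinates of $\mu^{L-\ell}v_\ell$ form $b$. The remaining part $v'$ of $v_\ell$ has $|v'|^2=P_\ell$. If $W'$ denotes the corresponding rows of $W_\ell$, this part contributes $\langle v,h\rangle$ with $v=\mu^{L-\ell+1}W'^\sT v'$, together with noise of variance $\nu^2\mu^{2(L-\ell)}P_\ell$. Integrating out the noise gives \eqref{eq:collapse}. Integrating out $v$ gives \eqref{eq:collapse0}.
\end{proof}

The case $\ell=1$, $m=0$ is formula \eqref{eq:KR}.

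\section{Proof of the partial central limit theorem}\label{app:clt}

We prove Theorem~\ref{thm:clt}. Write $h=h(x)$ and $N_W(x)=A^\sT\sigma_\perp(Wh)$. For a fixed $V\in\R^{k'\times r}$, define
\[
T_V(W)=\E_zF\big(z,\mu V^\sT h+N_W(x)\big)-\E_{z,\xi}F\big(z,\mu V^\sT h+\nu A^\sT\xi\big).
\]
We must bound $T_V(W)$ at $V=W^\sT A$. Below, $\vartheta$ denotes any quantity that tends to zero as $\delta,\eta\to0$ and $n\to\infty$, uniformly in $h,A,F,V$. By (G3), we can fix $R_1$ such that $\P(\|W\|_\op>R_1)\le e^{-\Lambda n}/2$.

\paragraph{Step 1: Typical weights.}
Let $z,z'$ be independent samples, put $h'=h(x')$, and let $w_j$ be the rows of $W$. Conditionally on $z,z'$,
\[
(N_W(x),N_W(x'))=\sum_j\big(a_j\sigma_\perp(\langle w_j,h\rangle),\ a_j\sigma_\perp(\langle w_j,h'\rangle)\big)
\]
is a sum of independent vectors in $\R^{2r}$. They are centered because $\sigma_\perp$ is odd.

By \eqref{eq:reg}, with probability $1-\vartheta$ over $z,z'$, the covariance of $(\langle w_j,h\rangle,\langle w_j,h'\rangle)$ is within $\vartheta$ of $I_2$. On that event, the third absolute moments of the summands add up to at most $C\delta R^2$, and the covariance of the sum is within $\vartheta$ of $\nu^2\,\mathrm{diag}(A^\sT A,A^\sT A)$. By Lyapunov's central limit theorem, the law of the sum is within $\vartheta$, in bounded Lipschitz distance, of the law of $(\nu A^\sT\xi,\nu A^\sT\xi')$ with $\xi,\xi'$ independent. The convergence is uniform because $A^\sT A$ ranges over a compact set.

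Let $\bar F(z)=\E_\xi F(z,\mu V^\sT h+\nu A^\sT\xi)$. Then
\[
\E_WT_V(W)^2=\E_{z,z'}\E_W\Big[\big(F(z,\mu V^\sT h+N_W(x))-\bar F(z)\big)\big(F(z',\mu V^\sT h'+N_W(x'))-\bar F(z')\big)\Big].
\]
The product is a bounded Lipschitz function of $(N_W(x),N_W(x'))$, and it has mean zero under the Gaussian law above. Hence $\E_WT_V(W)^2\le\vartheta$.

Next set $e(w)=\E_x\sigma_\perp'(\langle w,h\rangle)$ and $\gamma(W)=\sum_j|a_j|^2e(w_j)^2$. Since $\sigma_\perp'$ is bounded and continuous with $\E\sigma_\perp'(G)=0$,
\[
\E_w\,e(w)^2=\E_{x,x'}\E_w\big[\sigma'_\perp(\langle w,h\rangle)\,\sigma'_\perp(\langle w,h'\rangle)\big]\le\vartheta .
\]
So $\E\gamma(W)\le\vartheta$. By Markov's inequality, for each $V$ there is a set $\cA_V$ of probability at least $1/2$ on which
\begin{equation}\label{eq:typical}
|T_V(W)|\le\vartheta,\qquad\gamma(W)\le\vartheta,\qquad\|W\|_\op\le R_1 .
\end{equation}

\paragraph{Step 2: Rigidity of the nonlinear term.}
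Fix $\rho>0$. Let $W^0\in\cA_V$ and $W=W^0+E$ with $\|E\|_F\le\rho$. For a column $c\in\R^k$ of $A$, consider
\[
\phi(h)=\langle c,\sigma_\perp(Wh)-\sigma_\perp(W^0h)\rangle .
\]
The function $x\mapsto\phi(h(x))$ is odd, so (G1) gives $\E\phi(h)^2\le R^2\,\E|\nabla\phi(h)|^2$. With $D=\mathrm{diag}(c)$, which has norm at most $\delta$,
\[
\nabla\phi(h)=W^\sT D\big(\sigma_\perp'(Wh)-\sigma_\perp'(W^0h)\big)+E^\sT D\,\sigma_\perp'(W^0h).
\]
The first term has norm at most $(R_1+\rho)\,\delta\,\|\sigma''\|_\infty|Eh|$, and $\E|Eh|^2\le R^2\rho^2$ by \eqref{eq:reg}.

For the second term, split $\sigma_\perp'(W^0h)$ into its mean $(e(w_j^0))_j$ and its fluctuation. By (G1), the covariance matrix of the fluctuation has norm at most $(RR_1\|\sigma''\|_\infty)^2$. Therefore
\[
\E\big|E^\sT D\,\sigma_\perp'(W^0h)\big|^2\le\rho^2\gamma(W^0)+\rho^2\delta^2(RR_1\|\sigma''\|_\infty)^2 .
\]
Summing over the $r$ columns gives $\E_x|N_W-N_{W^0}|^2\le C_\rho(\delta^2+\gamma(W^0))$. Since $F$ is Lipschitz, \eqref{eq:typical} yields $|T_V(W)|\le C_\rho\vartheta$ whenever $W$ is within distance $\rho$ of $\cA_V$. By (G2),
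\begin{equation}\label{eq:fixedV}
\P\big(|T_V(W)|>C_\rho\vartheta\big)\le e^{-\rho^2k'/2}.
\end{equation}

\paragraph{Step 3: Union bound over the linear term.}
By \eqref{eq:reg}, $|T_V(W)-T_{V'}(W)|\le2R^2\|V-V'\|_F$. If $\|W\|_\op\le R_1$, then $\|W^\sT A\|_F\le R_1R$. The ball of this radius in $\R^{k'\times r}$ has an $\eps/(4R^2)$-net with at most $e^{Bk'}$ points, where $B$ depends only on $r,R,R_1,\eps$.

First choose $\rho$ so that $e^{(B-\rho^2/2)k'}\le e^{-\Lambda n}/2$, which is possible because $k'\ge n/C_0$. Then choose $\delta,\eta$ so small that $C_\rho\vartheta\le\eps/2$ for large $n$. A union bound of \eqref{eq:fixedV} over the net completes the proof. \qed

\section{Lindeberg swapping}\label{app:swap}

We prove Proposition~\ref{prop:layer}. For a set $\cG$ of weights, $Z_{\mathsf A}[\cG]$ and $Z_{\mathsf B}[\cG]$ denote the perturbed evidences with the integral restricted to $\cG$.

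\subsection{Reduction to finitely many readouts}

We claim that for some $r$ depending only on $m_{\ell+1},\dots,m_L$, the output depends on $g^{\ell+1}=W_{\ell+1}h^\ell$ only through $B^\sT g^{\ell+1}$. Here $B\in\R^{k_{\ell+1}\times r}$ has orthonormal columns and depends only on $W_{\ell+2},\dots,W_{L+1}$.

For $\ell=L$, take $r=1$ and $B=1$. Suppose the claim holds one layer higher, so that the output depends on $h^{\ell+1}$ only through $r'$ linear forms. Each of them is a function of the noise, of the first $m_{\ell+1}$ coordinates of $g^{\ell+1}$, and of one linear form in its other coordinates. So the claim holds with $r=m_{\ell+1}+r'$.

Put $A=W_{\ell+1}^\sT B\in\R^{k_\ell\times r}$, with rows $a_j$, and put $h=h^{\ell-1}(x)$. Both networks have output $\Phi(A^\sT h^\ell,\xi^{\ell+1},\dots,\xi^L)$ for the same function $\Phi$. The Lipschitz constant of $\Phi$ is bounded in terms of the operator norms of the upper weights. Define
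\[
\Psi(y,u)=\E_\xi\,\varphi_\Delta\big(y-\Phi(u,\xi)\big),\qquad u_0(x)=\sum_{j\le m}a_j\sigma(\langle w_j,h\rangle),
\]
where $w_j$ are the rows of $W_\ell$. Let $A_>$ and $W_>$ consist of the rows $j>m$ of $A$ and $W_\ell$. Then
\begin{equation}\label{eq:pAB}
p_\theta^{\mathsf A}(z)=\Psi\big(y,u_0+A_>^\sT\sigma(W_>h)\big),\qquad
p_\theta^{\mathsf B}(z)=\E_\xi\Psi\big(y,u_0+A_>^\sT(\mu W_>h+\nu\xi)\big).
\end{equation}
The risks $\cR^{\mathsf A}$ and $\cR^{\mathsf B}$ are averages over $z$ of the same expressions, with $\ltest$ in place of the likelihood.

\subsection{Localization}

Let $\cG_0$ be the set on which all $\|W_j\|_\op\le R_0$ and $h$ is $(R,\eta)$-regular. Its complement is negligible by Lemma~\ref{lem:regular}. On $\cG_0$ we have $\|A\|_F^2\le rR_0^2$. Set
\[
\cG=\cG_0\cap\{|a_j|\le\delta\text{ for all }j>m\}.
\]
For an orthogonal matrix $O$, the map $(W_\ell,W_{\ell+1})\mapsto(OW_\ell,W_{\ell+1}O^\sT)$ preserves the prior and $\cG_0$. It sends $A$ to $OA$.

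By \eqref{eq:pAB}, the likelihood and the risk of network $\mathsf B$ are invariant when $O=I_m\oplus O'$. For Haar distributed $O'$ and large $n$, all rows of $O'A_>$ have norm at most $\delta$ with probability at least $1/2$. Indeed, the fourth moment of the norm of each row is $O(n^{-2})$. Averaging over $O'$ gives
\begin{equation}\label{eq:locB}
Z_{\mathsf B}[\cG]\ge\tfrac12Z_{\mathsf B}[\cG_0],\qquad\P_\theta(\cG)\ge\tfrac14 .
\end{equation}

The likelihood and the risk of network $\mathsf A$ are invariant when $O$ is a permutation matrix. On $\cG_0$, at most $rR_0^2/\delta^2$ rows of $A$ have norm above $\delta$. If $m$ is at least this number, a uniform permutation places all of them among the first $m$ rows with probability at least $k_\ell^{-m}$. Hence
\begin{equation}\label{eq:locA}
Z_{\mathsf A}[\cG]\ge k_\ell^{-m}Z_{\mathsf A}[\cG_0]\qquad\text{if }m\ge rR_0^2/\delta^2 .
\end{equation}

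\subsection{Swapping the samples}

Fix $\eps_1>0$. Take $\delta,\eta$ from Theorem~\ref{thm:clt} with accuracy $\eps_1$, with $\Lambda=3\Lambda_0$, and with a constant $R$ that is large in terms of $R_0,r,\Delta,\sigma,L$. \emph{These choices do not depend on $m$.}

Write $D_\theta=p_\theta^{\mathsf A}-p_\theta^{\mathsf B}$, and let $\psi(z)$ be any fixed function with $|\psi|\le\|\varphi_\Delta\|_\infty$. Condition on all weights except $W_>$. Apply Theorem~\ref{thm:clt} to $F(z,u)=\psi(z)\Psi(y,u_0(x)+u)$. By \eqref{eq:pAB},
\begin{equation}\label{eq:weak}
\P_\theta\big(\theta\in\cG,\ |\E_z\psi(z)D_\theta(z)|>\eps_1\big)\le e^{-3\Lambda_0n}.
\end{equation}
In the same way, $|\cR^{\mathsf A}-\cR^{\mathsf B}|\le\eps_1$ on $\cG$ outside a negligible event.

For $0\le q\le n$, define
\[
Y_q=\E_\theta\Big[\one_\cG\,e^{n\tau\cR^{\mathsf B}(\theta)}\prod_{i\le q}p_\theta^{\mathsf B}(z_i)\prod_{i>q}p_\theta^{\mathsf A}(z_i)\Big].
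\]
Then $Y_n=Z_{\mathsf B}[\cG]$. Also $|\log Y_0-\log Z_{\mathsf A}[\cG]|\le\eps_1n+1$ with probability $1-o(1)$.

Fix $q\geq 1$. Let $\langle\cdot\rangle$ be the probability measure proportional to the integrand of $Y_q$ with the $q$-th factor removed. It is independent of $z_q$, and
\[
\log Y_q-\log Y_{q-1}=\log\langle p^{\mathsf B}_\theta(z_q)\rangle-\log\langle p^{\mathsf A}_\theta(z_q)\rangle .
\]
With probability $1-o(1)$, condition \eqref{eq:data} holds for $S=[n]\setminus\{q\}$. By Lemma~\ref{lem:apriori}, the measure $\langle\cdot\rangle$ then has density at most $e^{2\Lambda_0n}$ with respect to the prior.

Condition on the samples in $S$ and take $\psi(z)=\langle D_\theta(z)\rangle$. This function does not depend on $\theta$, so \eqref{eq:weak} applies and gives
\[
\E_z\psi(z)^2=\big\langle\E_z\psi(z)D_\theta(z)\big\rangle\le\eps_1+Ce^{-\Lambda_0n}.
\]
Averaging over the other samples, we get $\E\big|\langle p_\theta^{\mathsf A}(z_q)\rangle-\langle p_\theta^{\mathsf B}(z_q)\rangle\big|\le\sqrt{\eps_1}+o(1)$.

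It remains to pass to logarithms. For $\theta\in\cG$, the output of either network is an odd $C$-Lipschitz function of the Gaussian vector $(x,\xi)$, with $C$ independent of $m$. Its fourth moment is therefore bounded, by (G1). By \eqref{eq:jensen}, Jensen's inequality and $\E y^4\le C_y$, both $\log\langle p_\theta^{\mathsf A}(z_q)\rangle$ and $\log\langle p_\theta^{\mathsf B}(z_q)\rangle$ have bounded second moments.

For $\alpha_1,\alpha_2>0$ and $0<t<1$,
\[
|\log\alpha_1-\log\alpha_2|\le\frac{|\alpha_1-\alpha_2|}{t}+\big(|\log\alpha_1|+|\log\alpha_2|\big)\one\{\min(\alpha_1,\alpha_2)<t\}.
\]
Use the Cauchy--Schwarz and Chebyshev inequalities on the last term, take $t=\eps_1^{1/4}$, and sum over $q$. This gives
\begin{equation}\label{eq:swap}
\frac1n\E|\log Y_n-\log Y_0|\le\eps_1^{1/4}+\frac{C}{\log(1/\eps_1)}+o(1).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:layer}}

Given $\eps>0$, use \eqref{eq:swap} and Markov's inequality to choose $\eps_1$, and hence $\delta$ and $\eta$, so that the following holds. For every fixed $m$ and all large $n$, with probability at least $1-\eps/2$,
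\[
\big|\log Z_{\mathsf A}[\cG]-\log Z_{\mathsf B}[\cG]\big|\le\eps n/2 .
\]
Part (a) follows from $Z_{\mathsf A}(\tau)\ge Z_{\mathsf A}[\cG]$, from \eqref{eq:locB}, and from the negligibility of $\cG_0^c$, since $\eps$ is arbitrary. For part (b), take $m=\lceil rR_0^2/\delta^2\rceil$ and use \eqref{eq:locA}, the bound $Z_{\mathsf B}[\cG]\le Z_{\mathsf B}(\tau)$, and $m\log k_\ell=o(n)$. \qed

\section{Validity and failure of kernel renormalization}

In this appendix, statements about the data hold with probability $1-o(1)$. We use the notation of Lemma~\ref{lem:collapse}.

\subsection{Proof of Theorem~\ref{thm:exact}}

The lower bound is Theorem~\ref{thm:main}(a) with $\bfm=\mathbf 0$. For the upper bound, fix $\ell$ and consider
\[
\bfm=(m_1,\dots,m_{\ell-1},m,0,\dots,0),\qquad\bfm'=(m_1,\dots,m_{\ell-1},0,\dots,0).
\]
We show that
\begin{equation}\label{eq:remove}
\log Z_{\bfm}(\tau)\le\log Z_{\bfm'}(\tau)+C\tau^2n+O(1),
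\end{equation}
with $C$ independent of $\bfm$. Applying this for $\ell=L,\dots,1$ and using Theorem~\ref{thm:main}(b) proves the theorem.

\paragraph{Step 1: A good event.}
Let $t=\Gamma^{-1}\by$, so that $|t|\le|\by|/\Delta$. Let $H^j$ be the activation matrix of layer $j$ on the training set, and put $\rho_j=\|H^j\|_\op/\sqrt{k_j}$. Thus $H^0=X$ and $H=H^{\ell-1}$. We claim that there are constants $B\geq2$ and $\zeta>0$ such that, outside a negligible event,
\begin{equation}\label{eq:gap}
Q_j\in[1/B,B]\ \text{ for }j\ge\ell,\qquad\lambda'\kappa^2\rho_{\ell-1}^2|t|^2/k_\ell\le1-\zeta .
\end{equation}

In case (ii), we have $\lambda'=1$, $\rho_0\le1+\sqrt{n/d}+o(1)$ and $|\by|^2\le n(\E y^2+o(1))$. The second condition is then the hypothesis, and the first follows from (G4).

In case (i), assume $c_0\le1$, so that $n\le k_{\min}$. Given $H^{j-1}$, the columns of $H^j$ are independent and centered. Each is a $(\kappa\rho_{j-1}+1)$-Lipschitz function of a standard Gaussian vector. So for unit vectors $u,u'$, the variable $u^\sT H^ju'$ is sub-Gaussian with this constant. A union bound over $1/4$-nets of the two spheres gives $\rho_j\le C(\rho_{j-1}+1)$ with probability at least $1-e^{-k_j}$.

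Since $\rho_0^2\le3(1+n/d)$, we conclude that with probability $1-Ce^{-ck_{\min}}$, all $Q_j\in[1/2,2]$ and $\rho_{\ell-1}^2\le C(1+n/d)$. Here $c,C$ depend only on $\sigma$ and $L$. For small $c_0$, the exceptional event is negligible and \eqref{eq:gap} holds with $B=2$ and $\zeta=1/2$.

In both cases, we also restrict to the event that $W_1,\dots,W_{\ell-1}$ and the matrix with rows $w_1,\dots,w_m$ have operator norms at most $R_0$. Its complement is negligible.

\paragraph{Step 2: Removing the nonlinear neurons.}
Fix $Q$ and the lower layers, and integrate over $v$ in \eqref{eq:collapse}. The normalizing constant is
\[
\cN(\by-U;\Gamma)=\cN(\by;\Gamma)\exp\big(\langle t,U\rangle-\tfrac12U^\sT\Gamma^{-1}U\big).
\]
The conditional law of $v$ is that of $v^0-\tilde v$, where $v^0$ has the conditional law for $U=0$ and
\[
\tilde v=\frac{\lambda}{k_{\ell-1}}H^\sT\Gamma^{-1}U,\qquad|\tilde v|^2\le\frac{\lambda}{k_{\ell-1}}\,U^\sT\Gamma^{-1}U .
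\]
On the good event, $\sum_jb_j\sigma(\langle w_j,h\rangle)-\langle\tilde v,h\rangle$ is an odd function of $(x,\xi)$ with Lipschitz constant at most $C(|b|+|\tilde v|)$. So (G1) gives
\[
|\cR(b,w,v^0-\tilde v)-\cR(0,w,v^0)|\le C(|b|+|\tilde v|),
\]
with $C$ independent of $\bfm$. Note that $\cR(0,w,v^0)$ does not depend on $w$. Since $k_{\ell-1},k_\ell\ge n/C_0$ and $\lambda,\lambda'$ are bounded above, Young's inequality gives
\[
Cn|\tau|\,(|b|+|\tilde v|)\le\frac{\zeta k_\ell}{4\lambda'}|b|^2+\frac12U^\sT\Gamma^{-1}U+C'\tau^2n .
\]
Hence the integral over $(b,w,v)$ is at most the corresponding integral with $b=0$, multiplied by
\[
e^{C'\tau^2n}\ \E_{b,w}\exp\Big(\langle t,U\rangle+\frac{\zeta k_\ell}{4\lambda'}|b|^2\Big).
\]

Each $\langle t,\sigma(Hw_j)\rangle$ is centered. As a function of the standard Gaussian vector $\sqrt{k_{\ell-1}}\,w_j$, it is $\kappa\rho_{\ell-1}|t|$-Lipschitz. By (G1) and \eqref{eq:gap},
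\[
\E_we^{\langle t,U\rangle}\le\exp\Big(\frac{(1-\zeta)k_\ell}{2\lambda'}|b|^2\Big).
\]
Since $b\sim N(0,\lambda'I_m/k_\ell)$, the expectation over $(b,w)$ is at most $(\zeta/2)^{-m/2}$. Finally, by (G4), we may replace the law of $Q_\ell$ on $[1/B,B]$ by that of $\chi_{k_\ell}^2/k_\ell$ at the cost of a constant factor. What remains is at most \eqref{eq:collapse} for the type $\bfm'$. This proves \eqref{eq:remove}. \qed

\subsection{Proof of Theorem~\ref{thm:fail}}

Constants in this proof depend only on $\sigma,L,\Delta,C_y,a_0,\varrho$. Replacing $u$ by $-u$ if necessary, assume $\E[y\sigma_\perp(\langle u,x\rangle)]\ge\varrho$. The hypotheses give $d\le c_1n/a_0$, so we may assume $n\ge4d$.

Let $M=\lceil\sqrt{k_1/d}\,\rceil$, which takes finitely many values. By Theorem~\ref{thm:main}(a), it suffices to bound $Z_{(M,0,\dots,0)}$ from below. We use \eqref{eq:collapse0} with $\ell=1$. By (G4), there is a constant $B$ such that $Q\in[1/B,B]^L$ outside a negligible event. On this box, $\lambda,\lambda'$ and $s$ are bounded above and below. Using (G4) again, it is enough to prove that uniformly on the box,
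\begin{equation}\label{eq:goal}
\log\frac{\E_{b,w}\,\cN(\by-U;\Gamma)}{\cN(\by;\Gamma)}\ge2cn .
\end{equation}

\paragraph{Step 1: A change of measure.}
Fix $\eps\in(0,1)$. Consider the law under which, independently,
\[
b_j\sim N(\varrho/M,\ \lambda'/k_1),\qquad w_j\sim N(u,\ \eps^2I/d).
\]
Its relative entropy with respect to the prior is
\[
\frac{\varrho^2k_1}{2\lambda'M}+\frac{Md}{2}(\eps^2-\log\eps^2)\le C_\eps\big(\sqrt{k_1d}+d\big).
\]
Let $\phi=\sigma(Xu)$. Under the new law, $\E|U-\varrho\phi|^2\le C\eps^2n+o(n)$. Also $\Gamma\succeq\Delta I$, $|\by|^2\le Cn$ and $|\phi|^2=(1+o(1))n$. By the Gibbs variational inequality, the left side of \eqref{eq:goal} is at least
\begin{equation}\label{eq:gain}
\varrho\,\by^\sT\Gamma^{-1}\phi-\frac{\varrho^2}{2}\phi^\sT\Gamma^{-1}\phi-C\eps n-C_\eps\big(\sqrt{k_1d}+d\big)-o(n).
\end{equation}

\paragraph{Step 2: The gain in likelihood.}
Write $\phi=\mu Xu+\phi_\perp$ with $\phi_\perp=\sigma_\perp(Xu)$. Since $\Gamma=\lambda XX^\sT/d+sI$, we have $X^\sT\Gamma^{-1}X\preceq(d/\lambda)I$. By Cauchy--Schwarz, $|\by^\sT\Gamma^{-1}Xu|\le C\sqrt{nd}$.

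Let $\Pi$ be the projection onto the column space of $X$. The matrix $\Gamma^{-1}-I/s$ has norm at most $1/s$ and vanishes on the orthogonal complement of that space. Hence
\[
\by^\sT\Gamma^{-1}\phi_\perp\ge\big(\langle\by,\phi_\perp\rangle-|\by|\,|\Pi\phi_\perp|\big)/s .
\]
By Chebyshev's inequality, $\langle\by,\phi_\perp\rangle\ge(\varrho-o(1))n$.

The component of $X^\sT\phi_\perp$ along $u$ is $O_\P(\sqrt n)$, because $\E[G\sigma_\perp(G)]=0$. Given $Xu$, its orthogonal component is $N(0,|\phi_\perp|^2I_{d-1})$. So $|X^\sT\phi_\perp|^2\le Cnd$. The smallest singular value of $X$ is at least $\sqrt n/3$ by (G3), and therefore $|\Pi\phi_\perp|\le C\sqrt d$.

Finally, $\phi^\sT\Gamma^{-1}\phi\le(1+o(1))n/s$. Thus \eqref{eq:gain} is at least
\[
\frac{\varrho^2n}{2s}-C\eps n-C_\eps\big(\sqrt{k_1d}+\sqrt{nd}\big)-o(n).
\]
Choose $\eps$ small, and then $c_1$ small. This proves \eqref{eq:goal}. \qed

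\subsection{Proof of Theorem~\ref{thm:explicit}}

Fix $m$ and let $\Sigma=XX^\sT/d$. By (G3), $\|\Sigma-I\|_\op\to0$. In \eqref{eq:collapse0} we have $\Gamma=Q(\mu^2\Sigma+\nu^2I)+\Delta I$, and we may write $Xw_j=\Sigma^{1/2}g_j$ with independent $g_j\sim N(0,I_n)$.

For a large constant $B$, the complement of the event
\[
Q\in[1/B,B],\qquad|b|\le B,\qquad\max_j|g_j|\le B\sqrt n
\]
is negligible. On this event, replacing $\Sigma$ by $I$ changes the logarithm of the integrand by $o(n)$, uniformly. With $\Sigma=I$, the integral over the $g_j$ factorizes over the samples. Hence
\[
\log Z_m=\log\E_{Q,b}\Big[\one\{Q\in[1/B,B],\ |b|\le B\}\prod_{i=1}^np_{Q,b}(y_i)\Big]+o_\P(n).
\]

On this compact set, $\log p_{Q,b}(y)$ is continuous in $(Q,b)$ and bounded in absolute value by $C(1+y^2)$. By the uniform law of large numbers, $n^{-1}\sum_i\log p_{Q,b}(y_i)$ converges uniformly to $\int\log p_{Q,b}\,d\pi$.

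The pair $(Q,b)$ satisfies a large deviation principle with speed $k_1$ and rate $(Q-1-\log Q+|b|^2)/2$. This rate is coercive, and $p_{Q,b}\le\|\varphi_\Delta\|_\infty$. So for large $B$, Laplace's method shows that $n^{-1}\log Z_m$ converges to the inner supremum in \eqref{eq:explicit}. The case $m=0$ gives the limit for $Z_\KR$, and Theorem~\ref{thm:main} gives \eqref{eq:explicit}. \qed

\end{document}
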